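\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\nit}[1]{\textbf{\emph{#1}}}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{definition}[prop]{Definition}

\title{Regular theory and the $K(\pi,1)$ problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Deligne and Bessis, the space of regular orbits of a finite complex reflection group is aspherical. Two conjectures predict the same property for larger classes of spaces. The first, due to Kontsevich and Zorich, concerns the strata of abelian differentials. The second, attributed to Arnol'd, Pham and Thom, concerns the discriminant complements of isolated hypersurface singularities.

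We disprove both conjectures. A part of the regular theory of complex braid groups holds in every aspherical manifold, and we use it as an obstruction. The first conjecture fails for the principal stratum in every genus $g\geqslant 3$, and for the minimal stratum in every genus $g\geqslant 4$. The second one fails for six general concurrent lines in the plane.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Reflection groups, regular loci}
Let $W$ be a finite complex reflection group, and let $X$ be the complement of its reflecting hyperplanes. The space $X/W$ is \nit{aspherical}: its universal cover is contractible. This was proved by Deligne \cite{del} for real groups, and the last complex cases are due to Bessis \cite{bes}.

The group $\mu_d$ of $d$-th roots of unity acts on $X/W$ by scalar multiplication. Regular theory describes its fixed locus in terms of the braid group $B(W)=\pi_1(X/W)$ and of the full twist $z_P$. Completing a theorem of Bessis, Garnier \cite{gar} proved the following properties for every $W$.
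\begin{enumerate}[\quad (A)]
\item The full twist has a $d$-th root exactly when $(X/W)^{\mu_d}$ is nonempty.
\item All these roots are conjugate.
\item The group $\pi_1((X/W)^{\mu_d})$ maps isomorphically onto the centralizer of such a root.
\end{enumerate}
Regular loci are a tool for proving asphericity: this is how the group $G_{31}$ is handled in \cite{bes}. Here we use them in the opposite direction.

\subsection{Two conjectures}
Let $\kappa=(k_1,\ldots,k_r)$ be a partition of $2g-2$. The \nit{stratum} $\Hh(\kappa)$ is the orbifold of pairs $(C,\omega)$, where $C$ is a compact Riemann surface of genus $g$ and $\omega$ is a holomorphic $1$-form with zeros of orders $k_1,\ldots,k_r$. One calls $\Hh(1,\ldots,1)$ the \nit{principal stratum} and $\Hh(2g-2)$ the \nit{minimal stratum}.

Kontsevich and Zorich \cite{kz1} conjectured that every connected component of $\Hh(\kappa)$ is aspherical as an orbifold. This is true for the hyperelliptic components, which reduce to configuration spaces of points on a line. Looijenga and Mondello \cite{lm} deduced it for $\Hh^{\mathrm{odd}}(4)$ and $\Hh(3,1)$ from Deligne's theorem in types $E_6$ and $E_7$.

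Let now $f$ be a holomorphic germ with an isolated singularity. In the base of a versal deformation of $\{f=0\}$, the singular fibers form a hypersurface, the discriminant. We write $U(f)$ for its complement in a small ball. The homotopy type of the \nit{discriminant complement} $U(f)$ depends only on the singularity, and it does not change when one adds to $f$ the square of a new variable.

For a simple singularity, $U(f)$ has the homotopy type of $X/W$, where $W$ is of type $A$, $D$ or $E$. The conjecture that $U(f)$ is always aspherical is attributed to Arnol'd, Pham and Thom. We refer to \cite{all} for this problem and for conditional positive results. Kn\"orrer \cite{kno} showed that its analogue for complete intersections is false.

\subsection{Main results}

\begin{theo}\label{strata}
Let $g\geqslant 3$, and let $\kappa\neq (4),(2,1,1)$ be a partition of $2g-2$ in which each odd entry occurs an even number of times.
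\begin{enumerate}[\quad (a)]
\item Some component of $\Hh(\kappa)$ is not aspherical.
\item Assume moreover that $\kappa$ has an odd entry, or that $g\geqslant 16$, or that $\kappa=(2g-2)$ with $g\geqslant 7$. Then a component of $\Hh(\kappa)$ is aspherical if and only if it is hyperelliptic.
\end{enumerate}
In particular, the principal stratum is not aspherical for any $g\geqslant 3$.
\end{theo}

\begin{theo}\label{sing}
Let $q\geqslant 3$ be a prime power, and let $f=f_{2q}+f_{3q}$ be a general sum of two forms of degrees $2q$ and $3q$ in two variables. Then $U(f)$ is not aspherical. The same holds when $f$ is a general binary form of degree $6$.
\end{theo}

Here ``general'' means outside a proper analytic subset. The last example is a homogeneous plane curve singularity with Milnor number $25$. Adding squares gives counterexamples of every positive dimension.

We know of no earlier counterexample to either conjecture, but the ingredients have precedents. The use of Smith theory on the universal cover of an aspherical manifold is classical \cite{cr}. So is the failure of asphericity for generic sections of hyperplane arrangements \cite{ran}. We also recall, without having been able to consult it, a recent preprint of D.~Chen, J.~Huang, Y.~Qiu and F.~Yu on non-aspherical strata of differentials with poles in genus one, including quadratic differentials. We claim no novelty for this genus one phenomenon, which underlies Section \ref{ell}.

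In both proofs we find a fixed locus which carries a free abelian group of rank greater than its homotopical dimension. Section \ref{prel} collects some standard tools, and Section \ref{reg} shows that such a locus cannot occur in an aspherical manifold. In Section \ref{ell} we construct these loci from cyclic covers of elliptic curves, and we deduce Theorem \ref{strata} in Section \ref{abel}. Theorem \ref{sing} is proved in Section \ref{plane}. Section \ref{quad} treats the principal stratum of holomorphic quadratic differentials.

The method needs a symmetric surface, so it does not decide every stratum. It also does not say which homotopy group is nonzero.

\section{Preliminary results}\label{prel}
Throughout, $q$ is a power of a prime $p$. A space is \nit{$\F_p$-acyclic} if it has the $\F_p$-homology of a point. It is then nonempty and connected. We write $\Conf_n$ for the space of ordered $n$-tuples of distinct points of $\C$, and $P_n=\pi_1(\Conf_n)$ for the pure braid group.

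\subsection{Topological tools}
We will use the following classical theorems.
\begin{enumerate}[\quad (T1)]
\item (Smith, see \cite[Chapter III]{bre}.) If a finite $p$-group acts smoothly on a contractible manifold, then its fixed locus is $\F_p$-acyclic.
\item (Andreotti--Frankel, see \cite[\S 7]{mil}.) A Stein manifold of complex dimension $c$ has the homotopy type of a CW complex of dimension at most $c$.
\item (Lefschetz theorem, \cite{hl}, \cite[Part II, 5.1]{gm}.) Let $\overline{N}$ be a smooth connected projective variety of dimension at least $3$, and let $N$ be the complement of a proper closed subvariety $A$. Let $H$ be a hyperplane transverse to all strata of a Whitney stratification of $(\overline N,A)$. Then $N\cap H$ is connected, and $\pi_1(N\cap H)\to\pi_1(N)$ is an isomorphism.
\item (\cite[Chapter 3]{fm}.) On a compact oriented surface with marked points, consider disjoint and pairwise non-isotopic simple closed curves. Assume that none of them bounds a disk with at most one marked point. Then their Dehn twists are a basis of a free abelian subgroup of the mapping class group relative to the boundary.
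\end{enumerate}

\subsection{Generic sections of reflection arrangements}
Let $V$ be the complexification of a Euclidean space, and let $X\subset V$ be the complement of an essential real reflection arrangement. A \nit{flat} is an intersection of reflecting hyperplanes.

\begin{lem}\label{lef}
The inclusion $X\cap H\to X$ induces an isomorphism of fundamental groups in each of the following cases.
\begin{enumerate}[\quad (a)]
\item $\dim V\geqslant 4$, and $H$ is a linear hyperplane containing no flat of dimension one.
\item $\dim V\geqslant 3$, and $H$ is the quadric $\langle z,z\rangle=c$, with $c\neq 0$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Every nonzero flat contains a flat of dimension one. So $\PP(H)$ is transverse to the stratification of $\PP(V)$ by flats, and (T3) applies to $X/\C^*$. Any root trivializes the bundle $X\to X/\C^*$, and the result follows.

(b) Stratify $\PP(V\oplus\C)$ using the flats and the hyperplane at infinity. The flats are defined over $\mathbb R$, so the quadratic form is nondegenerate on each of them. The closure of $H$ is therefore transverse to all strata. It is a hyperplane section for the Veronese embedding, and (T3) applies to $X$.
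\end{proof}

\section{Regular theory in aspherical manifolds}\label{reg}
Let $Y$ be a connected aspherical manifold, and let $\pi$ be the group of deck transformations of its universal cover $\widetilde Y$. Let $\gamma$ be a diffeomorphism of $Y$ with $\gamma^q=1$. A lift $\widetilde\gamma$ of $\gamma$ to $\widetilde Y$ will be called \nit{regular} if $\widetilde\gamma^q=1$. The following statement is essentially known (cf.\ \cite{cr}).

\begin{prop}\label{smith}\leavevmode
\begin{enumerate}[\quad (A)]
\item There is a regular lift if and only if $Y^\gamma$ is nonempty.
\item The $\pi$-conjugacy classes of regular lifts are in bijection with the components of $Y^\gamma$.
\item Let $F$ be the component attached to $\widetilde\gamma$. The fixed locus $\widetilde F$ of $\widetilde\gamma$ is an $\F_p$-acyclic Galois cover of $F$. Its group is $C_\pi(\widetilde\gamma)$, which is the image of $\pi_1(F)\to\pi$ for a basepoint chosen in $\widetilde F$.
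\end{enumerate}
\end{prop}
\begin{proof}
A point of $\widetilde Y$ above $Y^\gamma$ is fixed by exactly one lift of $\gamma$, and this lift is a locally constant function of the point. It is regular, since its $q$-th power is a deck transformation with a fixed point. Conversely, the fixed locus of a regular lift is $\F_p$-acyclic by (T1), hence nonempty and connected.

The fixed loci of the regular lifts are thus the components of the preimage of $Y^\gamma$. This bijection is $\pi$-equivariant. We obtain the three statements by taking orbits and stabilizers.
\end{proof}

\begin{rem}
Take $Y=X/W$, and let $\gamma$ be multiplication by $e^{2i\pi/q}$. Lifting the circle action gives a lift $R$ of $\gamma$ which commutes with $B(W)$ and satisfies $R^q=z_P$. The lift $\rho^{-1}R$ is regular exactly when $\rho^q=z_P$. So Proposition \ref{smith} is a weak form of the theorem of \cite{gar}.
\end{rem}

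\begin{cor}\label{obs}
Let $F$ be a component of $Y^\gamma$ having the homotopy type of a CW complex of dimension at most $c$. Then the image of $\pi_1(F)\to\pi_1(Y)$ contains no copy of $\Z^{c+1}$.
\end{cor}
\begin{proof}
Let $A\simeq\Z^{c+1}$ lie in this image. It acts freely on the $\F_p$-acyclic space $\widetilde F$, so the Cartan--Leray spectral sequence gives
\[H_{c+1}(\widetilde F/A,\F_p)=H_{c+1}(A,\F_p)\neq 0.\]
But $\widetilde F/A$ covers $F$, so it has the homotopy type of a CW complex of dimension at most $c$.
\end{proof}

\section{Cyclic covers of elliptic curves}\label{ell}

\subsection{Balanced configurations}
Let $m=(m_1,\ldots,m_n)$ be a sequence of nonzero integers with sum zero. We consider the space of \nit{balanced configurations}
\[M(m):=\Big\{z\in\Conf_n~\Big|~\sum m_iz_i=0\Big\}.\]
A \nit{block} is a minimal nonempty subset $I$ of $\{1,\ldots,n\}$ such that $\sum_{i\in I}m_i=0$.

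\begin{definition}
The sequence $m$ is \nit{long} if $\{1,\ldots,n\}$ has a partition into $b$ blocks with $n-b\geqslant 4$.
\end{definition}

A partition into blocks always exists, and every block has at least two elements. Hence $m$ is long as soon as $n\geqslant 7$.

\begin{lem}\label{twists}
If $m$ is long, then $M(m)$ is nonempty, and there is a morphism $\Z^{n-1}\to\pi_1(M(m))$ whose image in $P_n$ is generated by the Dehn twists along $n-1$ disjoint circles. These circles enclose pairwise distinct sets of at least two marked points.
\end{lem}
\begin{proof}
Let $I_1,\ldots,I_b$ be a partition into blocks with $n-b\geqslant 4$. Let $V$ be the space of vectors $u\in\C^n$ whose coordinates have sum zero on each $I_j$. It has dimension $n-b$. It is the reflection representation of the product of the symmetric groups of the $I_j$, and we write $X$ for the complement of the arrangement.

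A flat of dimension one is spanned by the projection to $V$ of the indicator vector of a proper nonempty subset $J$ of some $I_j$. The linear form $\ell(u)=\sum m_iu_i$ takes the value $\sum_{i\in J}m_i\neq0$ on this vector. For $H=\ker \ell$, Lemma \ref{lef}(a) gives
\[\pi_1(X\cap H)\simeq\pi_1(X)= P_{|I_1|}\times\cdots\times P_{|I_b|}.\]

We now place the blocks around $b$ distinct centers. For $c\in\Conf_b$ and $u\in X\cap H$, set
\[z_i:=c_j+\epsilon(c,u)\,u_i\qquad (i\in I_j).\]
Here $\epsilon$ is a positive continuous function, small enough for the blocks to lie in disjoint disks centered at the $c_j$. Since each block has total weight zero, we have $\sum m_iz_i=\epsilon\,\ell(u)=0$. We obtain a map $\Conf_b\times(X\cap H)\to M(m)$, hence a morphism
\[P_b\times P_{|I_1|}\times\cdots\times P_{|I_b|}\to\pi_1(M(m)).\]

In each factor $P_k$, take the $k-1$ twists along nested circles enclosing $2,3,\ldots,k$ points. Together they generate a free abelian group of rank $(b-1)+(n-b)=n-1$. A twist of $P_{|I_j|}$ is sent to the corresponding twist in the $j$-th disk. A twist of $P_b$ is sent to the corresponding twist around a union of disks, multiplied by the inverses of the twists around these disks. So the image in $P_n$ is as stated.
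\end{proof}

We say that points $x_1,\ldots,x_n$ of an elliptic curve $E=\C/L$ form a \nit{small balanced configuration} if they come from a point of $M(m)$ lying in a round disk that embeds in $E$. By Abel's theorem, the divisor $\sum m_ix_i$ is then principal.

\subsection{A criterion for non-asphericity}
In view of Section \ref{quad}, we allow quadratic differentials. Let $\nu\in\{1,2\}$, and let $\omega$ be a nonzero holomorphic section of $K_C^{\otimes\nu}$, where $C$ has genus at least $2$. Let $\gamma$ be an automorphism of $C$ of order $q$ with $\gamma^*\omega\in\C\omega$. Assume that $E=C/\langle\gamma\rangle$ has genus one.

The differential $\omega^q$ is invariant, so it is the pullback of $\phi\,dz^{\nu q}$ for a meromorphic function $\phi$ on $E$. Let $x_1,\ldots,x_n$ be the points of $E$ which are branch points or images of zeros of $\omega$. The divisor of $\phi$ has the form $\sum m_ix_i$.

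\begin{prop}\label{crit}
Assume that the $m_i$ are nonzero, that $m$ is long, and that the $x_i$ form a small balanced configuration. Then the component of the stratum containing $(C,\omega)$ is not aspherical.
\end{prop}
\begin{proof}
\emph{Step 1: passing to Teichm\"uller space.} Let $\sum k_jP_j$ be the divisor of $\omega$, and let $\Tt$ be the Teichm\"uller space of $C$ marked at the $P_j$. Consider the locus of points $(C',P'_j)\in\Tt$ at which the divisor class
\[\eta:=\sum k_jP'_j-\nu K_{C'}\]
vanishes. Let $\Yy$ be its component containing the basepoint.

The differentials with divisor $\sum k_jP_j'$ form a $\C^*$-bundle $\Yy^*\to\Yy$. The space $\Yy^*$ is a complex manifold \cite{vee}, and it is an orbifold cover of the component under study. The quotient $\Yy$ is then also a complex manifold. The leading coefficient at $P_1'$ identifies the associated line bundle with a power of the cotangent line at $P_1'$. The latter is defined on the contractible space $\Tt$, so $\Yy^*$ is homeomorphic to $\Yy\times\C^*$. It is therefore enough to show that $\Yy$ is not aspherical.

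\smallskip
\emph{Step 2: the fixed locus.} The mapping class $\gamma$ acts on $\Tt$ and preserves $\Yy$. Passing to the quotient identifies $\Tt^\gamma$ with the Teichm\"uller space of $(E,x_1,\ldots,x_n)$ (see \cite{har}). This is the universal cover of
\[\Ee:=\{(\tau,x'_1,\ldots,x'_n)~|~\mathrm{Im}\,\tau>0,~x'_i\in\C/(\Z+\tau\Z)\text{ distinct},~x'_n=0\}.\]
Let $\Zz\subset\Ee$ be defined by $\sum m_ix'_i=0$. Identifying all the elliptic curves with $\mathbb R^2/\Z^2$, we see that $\Zz$ is homeomorphic to the product of the upper half-plane and of one fiber. This fiber is a smooth closed hypersurface in the complement of the diagonals in $(E\setminus\{0\})^{n-1}$, so it is affine of dimension $n-2$. By (T2), $\Zz$ has the homotopy type of a CW complex of dimension at most $n-2$.

Let $\Ff$ be the component of the preimage of $\Zz$ in $\Tt^\gamma$ which contains the basepoint. We claim that $\Ff$ is a component of $\Yy^\gamma$. Consider a point of $\Tt^\gamma$, with quotient map $\theta:C'\to E'$ and ramification divisor $R\sim K_{C'}$. We have
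\[q\sum k_jP'_j=\theta^*\Big(\sum m_ix'_i\Big)+\nu qR,\]
because this equality holds at the basepoint and involves only topological data. So $q\eta=0$ at every point above $\Zz$. A continuous family of $q$-torsion classes is locally constant, hence $\eta=0$ on $\Ff$, and $\Ff\subset\Yy^\gamma$.

Conversely, at a point of $\Yy^\gamma$, a differential with divisor $\sum k_jP'_j$ is an eigenvector of $\gamma$. Its $q$-th power descends to $E'$, so $\sum m_ix_i'$ is principal. Thus $\Yy^\gamma$ lies above $\Zz$, and the claim follows.

\smallskip
\emph{Step 3: an abelian group.} We shrink the configurations of Lemma \ref{twists} into a disk of $E$. This gives a morphism $\Z^{n-1}\to\pi_1(\Zz)$, which we may base at $(E,x_1,\ldots,x_n)$ since $M(m)$ is connected. Its image in the mapping class group of $(E,x_1,\ldots,x_n)$ is generated by $n-1$ twists with disjoint supports. By (T4), this image has rank $n-1$. Let $A$ be the subgroup generated by the $q$-th powers of these twists.

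Each of these $q$-th powers lifts to a homeomorphism of $C$ which is supported above an annulus and commutes with $\gamma$. The lifts have disjoint supports, so they generate an abelian group $\Lambda$ of mapping classes. It acts on $\Tt^\gamma$ as $A$, hence $\Lambda\simeq A\simeq\Z^{n-1}$. Being torsion-free, $\Lambda$ acts freely and properly on $\Tt$. It preserves $\Ff$, because $A$ comes from $\pi_1(\Zz)$, and therefore it preserves $\Yy$.

Set $Y:=\Yy/\Lambda$ and $F:=\Ff/\Lambda$. If $\gamma y=\lambda y$ with $y\in\Yy$ and $\lambda\in\Lambda$, then $\lambda^qy=y$, and so $\lambda=1$. Hence $Y^\gamma=\Yy^\gamma/\Lambda$, and $F$ is a component of $Y^\gamma$.

The space $F$ covers a component of $\Zz$, so it has the homotopy type of a CW complex of dimension at most $n-2$. Its fundamental group is the preimage of $A$ in $\pi_1(\Zz)$. Our morphism therefore restricts to $q\Z^{n-1}\to\pi_1(F)$, and the composition
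\[q\Z^{n-1}\to\pi_1(F)\to\pi_1(Y)\to\Lambda\]
is an isomorphism. By Corollary \ref{obs}, $Y$ is not aspherical. Neither is its cover $\Yy$.
\end{proof}

\section{Strata of abelian differentials}\label{abel}

\subsection{The construction}
Let $m$ be a long sequence with all $m_i>-q$, and with some $m_i$ prime to $p$. Choose a small balanced configuration on an elliptic curve $E$, and a function $\phi$ with divisor $\sum m_ix_i$. Let $C$ be the smooth model of the curve $y^q=\phi$, and set
\[\omega:=y\,dz,\qquad \gamma:y\mapsto e^{2i\pi/q}y.\]
The curve $C$ is connected, since it is totally ramified above some $x_i$. There are $e_i=\gcd(q,m_i)$ points above $x_i$, and the order of $\omega$ at each of them is
\begin{equation}\label{order}
\frac{m_i+q}{e_i}-1\geqslant 0.
\end{equation}
There are no other zeros. If $x_i$ is not a branch point, then $m_i$ is a positive multiple of $q$, and $\omega$ vanishes above $x_i$. So Proposition \ref{crit} applies: \emph{the component containing $(C,\omega)$ is not aspherical.}

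\subsection{Proof of Theorem \ref{strata}(a)}\label{two}
We take $q=2$. Group some entries of $\kappa$ in pairs of equal entries, so that all odd entries are paired. Let $r_0$ be the number of unpaired entries. We form $m$ from
\begin{enumerate}[\quad -]
\item one weight $k-1$ for each unpaired entry $k$,
\item one weight $2k$ for each pair $(k,k)$,
\item $N:=2g-2-r_0$ weights equal to $-1$.
\end{enumerate}
The sum of the weights is zero, and \eqref{order} gives the orders $\kappa$. A positive weight $w$ forms a block together with $w$ weights $-1$. For the resulting partition we have $n-b=N$. So it suffices to have $N\geqslant 4$.

The unpaired entries are even, so $r_0\leqslant g-1$, and every pairing works if $g\geqslant5$. If $g=4$, a maximal pairing has $r_0\leqslant 2$. If $g=3$, then $\kappa$ is $(2,2)$ or $(1,1,1,1)$, and we can take $r_0=0$. \qed

\begin{rem}
The sequence $(3,-1,-1,-1)$ has $n-b=3$, and for $q=2$ it leads to the aspherical component $\Hh^{\mathrm{odd}}(4)$. So the bound $4$ in the definition of a long sequence cannot be lowered.
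\end{rem}

\subsection{Proof of Theorem \ref{strata}(b)}
The components of the strata are classified in \cite{kz2}. If $\kappa$ has an odd entry, there is exactly one non-hyperelliptic component. Since hyperelliptic components are aspherical, part (a) settles this case.

Assume now that all entries are even and that $g\geqslant4$. There are exactly two non-hyperelliptic components. They are distinguished by the \nit{parity} of $h^0(C,\Theta)$, where $\Theta=\frac12\mathrm{div}(\omega)$. We have to realize both parities by our construction. The next lemma is a form of a result of Lanneau \cite{lan}.

\begin{lem}\label{parity}
Let $\iota$ be an involution of $C$ with $\iota^*\omega=-\omega$, and let $h$ be the genus of $C/\langle\iota\rangle$. Let $s$ be the number of fixed points of $\iota$ at which the order of $\omega$ is $2$ modulo $4$. Then
\[h^0(C,\Theta)\equiv \frac{g-1-s}{2}+1-h \pmod 2.\]
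\end{lem}
\begin{proof}
The invariant part of the direct image of $\mathcal O(\Theta)$ is a line bundle $L$ of degree $(g-1-s)/2$. The product $(u,v)\mapsto uv\,\omega$ defines the Serre duality between $H^0(C,\Theta)$ and $H^1(C,\Theta)$. As $\omega$ is anti-invariant, the anti-invariant part of $H^0$ is dual to the invariant part of $H^1$. Hence $h^0(C,\Theta)=h^0(L)+h^1(L)$, and we conclude by the Riemann--Roch theorem.
\end{proof}

We apply the lemma to $\iota=\gamma^{q/2}$. Our reference surface is the one of Section \ref{two} with no paired entry. It has $h=1$, and all its zeros are fixed by $\iota$. We look for a second surface with the other parity.

Suppose first that two entries of $\kappa$ are equal to $2$. Pairing them decreases $s$ by $2$ and keeps $h=1$, so it changes the parity.

Suppose now that at most one of the $r$ entries is equal to $2$, so that $g\geqslant 2r$. We take $q=4$. Let $R$ be the smallest integer with $R\geqslant r$ and $R\equiv 2\pmod 4$, and set $u:=g-1-3R/2$. If $u\geqslant 0$, we can form the sequence
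\[m=(k_1-3,\ldots,k_r-3,\underbrace{-3,\ldots,-3}_{R-r},\underbrace{-2,\ldots,-2}_{u}).\]
Its sum is zero. By \eqref{order} it gives the orders $\kappa$, and all the zeros are fixed by $\iota$. The quotient $C/\langle\iota\rangle$ is a double cover of $E$, branched at the $R$ points of odd weight. So $h=1+R/2$ is even, and the parity differs from that of the reference surface. It remains to check that $u\geqslant0$ and that $m$ is long.
\begin{enumerate}[\quad -]
\item Let $\kappa=(2g-2)$ and $g\geqslant7$. Then $R=2$, $u=g-4$ and $n=g-2$. Only one weight is positive, so there is only one block, and $n-1\geqslant4$.
\item Let $g\geqslant 16$. If $R\leqslant10$, then $3R/2\leqslant 15\leqslant g-1$. If $R\geqslant 14$, then $g-1\geqslant 2r-1\geqslant 2R-7\geqslant 3R/2$. So $u\geqslant0$ in both cases, and $n=g-1-R/2\geqslant\frac23(g-1)\geqslant 7$. \qed
\end{enumerate}

\begin{rem}
Other primes reach strata with unpaired odd entries. For instance, assume that $g\geqslant8$, that $r\leqslant g-1$, and that no $k_i$ is $2$ modulo $3$. Take $q=3$, the weights $k_i-2$, and $g-1-r$ weights $-2$. Then $n=g-1\geqslant7$, so some component of $\Hh(\kappa)$ is not aspherical.
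\end{rem}

\section{Plane curve singularities}\label{plane}
In this section we assume $q\geqslant3$. A \nit{form} is a homogeneous polynomial in $x,y$.

\subsection{The regular locus}\label{locus}
Let $S$ be the space of polynomials in $x,y$ of degree less than $4q$. Let $\Sigma\subset S$ be the connected manifold of sums $f=f_{2q}+f_{3q}$ of forms of the indicated degrees, with $f_{2q}$ squarefree. The Jacobian algebra of such an $f$ has dimension $(2q-1)^2$, and it is spanned by monomials of degree at most $4q-4$. So $S$ is the base of a versal deformation of $f$. Since the Milnor number is constant on $\Sigma$, the discriminants of these deformations are the germs of a single analytic hypersurface $D$, defined near $\Sigma$.

The group $\mu_q$ acts on $S$ by scaling the variables. It preserves $D$ and fixes $\Sigma$ pointwise. Using invariant balls, we get an action on $U(f)$ for every $f\in\Sigma$. The space $S^{\mu_q}$ is spanned by the forms of degrees $0,q,2q,3q$, so $\Sigma$ has codimension $q+2$ in it. The fixed locus $U(f)^{\mu_q}$ is the complement of a hypersurface in a ball, hence it is connected.

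Choose Whitney stratifications of $(D,\Sigma)$ and of $(D\cap S^{\mu_q},\Sigma)$. Let $\Sigma^\circ$ be the set of points whose strata are both open in $\Sigma$. It is the complement of a proper analytic subset, so it is connected and dense. Thom's isotopy lemma \cite[Part I, Chapter 1]{gm} has two consequences.
\begin{enumerate}[\quad -]
\item The homotopy type of $U(f)$ is the same for all $f\in\Sigma^\circ$.
\item For $f\in\Sigma^\circ$, the space $U(f)^{\mu_q}$ is homotopy equivalent to the complement of $D$ in a small ball normal to $\Sigma$ in $S^{\mu_q}$. This is a Stein manifold of dimension $q+2$.
\end{enumerate}
By (T2) and Corollary \ref{obs}, the first statement of Theorem \ref{sing} reduces to the following one.

\begin{prop}\label{rank}
For $f$ in a nonempty open subset of $\Sigma$, the image of $\pi_1(U(f)^{\mu_q})\to\pi_1(U(f))$ contains $\Z^{q+3}$.
\end{prop}

We will detect this subgroup by the monodromy $\pi_1(U(f))\to\Mod(M,\partial M)$, where $M$ is the Milnor fiber of $f$.

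\subsection{A family of affine curves}
Let $\varphi$ be a squarefree form of degree $2q$, and let $\psi$ be a form of degree $q$. Put $P:=\psi^2-\varphi$, and consider the affine curve
\begin{equation}\label{curve}
\varphi+2\psi+1=0,\qquad\text{that is,}\qquad (\psi+1)^2=P.
\end{equation}
At a singular point, Euler's relation gives $\varphi+\psi=0$. So the singular points are those where $\psi=-1$ and $dP=0$. In particular, the curve is smooth if $P$ is squarefree.

The curve has $2q$ ends, asymptotic to the lines $\varphi=0$. We cut it by a large ball and use these lines to trivialize its boundary. A compact family of smooth curves \eqref{curve}, with $\varphi$ close to a fixed form, then has a monodromy in $\Mod(M,\partial M)$.

Set $k:=q+3$ and
\[r_0:=c\,(x^{q-3}+y^{q-3}),\qquad \varphi_\epsilon:=y^{2q}-x^kr_0-\epsilon\, x^{q+1}y^{q-1}.\]
We choose the constant $c\neq0$ so that $\varphi_0$ is squarefree, which excludes finitely many values. Let $V=\{z\in\C^k~|~\sum z_i=0\}$ and $X=V\cap\Conf_k$.

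\begin{lem}\label{ift}
Near $0\in V$ there are holomorphic functions $\epsilon,a$, and holomorphic families of forms $\psi_z,r_z$ of degrees $q$ and $q-3$, with values $0,0,y^q,r_0$ at the origin, such that
\[\psi_z^2-\varphi_{\epsilon(z)}=r_z\prod_{i=1}^k\big(x-(a(z)+z_i)y\big).\]
Moreover, $\epsilon(z)=c'\sum z_i^2+O(|z|^3)$ with $c'\neq0$.
\end{lem}
\begin{proof}
Set $y=1$. We have $2q+1$ equations for the $2q+1$ coefficients of $(\psi,\epsilon,a,r)$, and they hold at the origin. There, the differential of the difference of the two sides with respect to the unknowns is
\[(\dot\psi,\dot\epsilon,\dot a,\dot r)\mapsto 2\dot\psi+\dot\epsilon\, x^{q+1}+k\dot a\,r_0\,x^{q+2}-\dot r\,x^{q+3}.\]
Since $\deg\dot\psi\leqslant q$ and $r_0(0)\neq0$, the terms of lowest degree show that this map is injective. So the implicit function theorem applies. Finally,
\[\prod (x-z_i)=x^k-\tfrac12\Big(\sum z_i^2\Big)x^{q+1}+O(|z|^3),\]
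which gives the last statement with $c'=-r_0(0)/2$.
\end{proof}

Let $C_z$ be the curve \eqref{curve} attached to $(\varphi_{\epsilon(z)},\psi_z)$. It is smooth for small $z\in X$, so we get a monodromy $P_k=\pi_1(X)\to\Mod(M,\partial M)$. Let $T_2,\ldots,T_k\in P_k$ be the twists along nested circles enclosing $2,\ldots,k$ points. Let $T_\partial\in\Mod(M,\partial M)$ be the product of the twists along the boundary components.

\begin{lem}\label{indep}
The monodromies of $T_2^2,\ldots,T_k^2$, together with $T_\partial$, generate a free abelian group of rank $k=q+3$.
\end{lem}
\begin{proof}
The curve $C_0$ has $q$ singular points, given by $x=0$ and $y^q=-1$. Near each of them, the functions $\xi=x/y-a(z)$ and $\eta=(\psi_z+1)/\sqrt{y^kr_z}$ are coordinates, and the equation of $C_z$ is
\[\eta^2=\prod(\xi-z_i).\]
Away from these points the family is trivial. So $M$ contains $q$ disjoint double covers of a disk branched at the $z_i$, and $P_k$ acts by lifting braids to all of them. Let $\Gamma_j\subset M$ be the full preimage of the circle defining $T_j$. The monodromy of $T_j^2$ is a product of positive powers of the twists along the components of $\Gamma_j$.

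Cut $M$ along all the $\Gamma_j$. The pieces inside $\Gamma_2$ are annuli. The pieces between $\Gamma_j$ and $\Gamma_{j+1}$ have Euler characteristic $-1$. The remaining pieces correspond to the irreducible components of $C_0$.

Such a component is stable under $\mu_q$, because every end of $C_0$ is. It avoids the origin, so its equation is $\mu_q$-invariant, and its degree is a multiple of $q$. It therefore has at least three ends, and the corresponding piece has negative Euler characteristic.

It follows that no component of a $\Gamma_j$ bounds a disk or is parallel to $\partial M$, and that isotopies between components occur only inside $\Gamma_2$. We conclude by (T4).
\end{proof}

\subsection{Proof of Theorem \ref{sing}}
In the family $C_z$, the leading form $\varphi_{\epsilon(z)}$ varies. The point is that the commutation relations can be realized with a constant leading form.

\begin{proof}[Proof of Proposition \ref{rank}]
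Let $K$ be the $2$-skeleton of a torus of dimension $k-1$, and let $H\subset V$ be the quadric $c'\sum z_i^2=1$. By Lemma \ref{lef}(b), there is a map $w:K\to X\cap H$ which sends a basis of $\pi_1(K)=\Z^{k-1}$ to $T_2^2,\ldots,T_k^2\in\pi_1(X)$.

As $\delta\to0$, the holomorphic function $\lambda\mapsto\delta^{-2}\epsilon(\delta\lambda w(v))$ converges to $\lambda^2$ near $\lambda=1$, uniformly in $v\in K$. For a small $\delta>0$, there is thus a continuous function $\lambda:K\to\C$, close to $1$, such that
\[\epsilon\big(\delta\lambda(v)w(v)\big)=\delta^2\qquad (v\in K).\]
The map $\delta\lambda w$ is homotopic to $w$ in $X$. We obtain a family of smooth curves
\[\varphi+2\psi_v+1=0\qquad(v\in K)\]
with the fixed leading form $\varphi=\varphi_{\delta^2}$, and with the monodromy of $T_2^2,\ldots,T_k^2$. Since $K$ is compact, we can replace $\varphi$ by any form in a small open neighborhood $\Omega$, keeping the $\psi_v$. The curves remain smooth and the monodromy is unchanged.

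Let now $f=\varphi+f_{3q}$, with $\varphi\in\Omega$ and $f_{3q}$ arbitrary. Such $f$ form a nonempty open subset of $\Sigma$. For a small $t_0>0$, consider the invariant polynomials
\[F_{v,t}:=f+2t^q\psi_v+t^{2q}\qquad (v\in K,~|t|=t_0).\]
They tend to $f$ as $t_0\to 0$, and they satisfy
\[t^{-2q}F_{v,t}(tx,ty)=\varphi+2\psi_v+1+t^qf_{3q}.\]
Fix a large $R$ before choosing $t_0$. In the ball of radius $Rt_0$, the curve $F_{v,t}=0$ is then a rescaled small perturbation of the curve $\varphi+2\psi_v+1=0$. Between this ball and the boundary of a small Milnor ball, the term $\varphi$ dominates, together with its derivatives. There the curve consists of $2q$ annuli close to the lines $\varphi=0$.

We have thus defined a map $K\times S^1\to U(f)^{\mu_q}$. Its monodromy along $K$ is that of $T_2^2,\ldots,T_k^2$. Along $S^1$, multiplication by $t/t_0$ trivializes the family up to a small perturbation, and it turns each boundary circle once. So the monodromy along $S^1$ is $T_\partial^{\pm1}$. By Lemma \ref{indep}, the composition
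\[\Z^{q+3}=\pi_1(K\times S^1)\to\pi_1(U(f)^{\mu_q})\to\pi_1(U(f))\to\Mod(M,\partial M)\]
is injective.
\end{proof}

This proves that $U(f)$ is not aspherical for $f\in\Sigma^\circ$. For the second statement of Theorem \ref{sing}, take $q=3$. Let $\mathfrak m=(x,y)$, and let $J$ be the Jacobian ideal of a squarefree sextic form $f_6$. We have $\mathfrak m^9=\mathfrak m^4J\subset \mathfrak m^2J$, so $f_6$ is $8$-determined. Hence $f_6+f_9$ is equivalent to $f_6$, and $U(f_6)$ is not aspherical for a general $f_6$. \qed

\section{A by-product for quadratic differentials}\label{quad}
The pairs $(C,\omega)$, where $\omega$ is a holomorphic quadratic differential with simple zeros, form a connected orbifold $\mathcal Q(1^{4g-4})$. It is the complement of a hypersurface in the cotangent bundle of the moduli space of curves of genus $g$.

\begin{prop}
The stratum $\mathcal Q(1^{4g-4})$ is not aspherical for any $g\geqslant3$.
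\end{prop}
\begin{proof}
Let $m$ consist of $2g-2$ weights $1$ and $2g-2$ weights $-1$. The blocks are the pairs of opposite weights, so $n-b=2g-2\geqslant4$, and $m$ is long. Choose a small balanced configuration on an elliptic curve $E$, and a function $\phi_0$ with divisor $\sum m_ix_i$.

Let $C\to E$ be a double cover branched at the poles of $\phi_0$. The curve $C$ has genus $g$. The pullback $\omega$ of $\phi_0\,dz^2$ is holomorphic, with $4g-4$ simple zeros. We apply Proposition \ref{crit} with $\nu=q=2$ and $\phi=\phi_0^2$. The weights are now the $2m_i$, which define the same blocks and the same balanced configurations as the $m_i$.
\end{proof}

\end{document}
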